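\documentclass[11pt]{article}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\bl}{\mathrm{bl}}
\newcommand{\avg}{\mathrm{avg}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}

\begin{document}

\title{Hardness of Bayesian Incentive Compatibility\\ for Sub-additive Agents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bei and Huang \cite{BH11} showed that combinatorial auctions with sub-additive agents admit an efficient, approximately Bayesian incentive compatible (BIC) mechanism that obtains almost half of the optimal welfare. This matches the best algorithm, but it requires priors of small support. We prove that without this requirement no constant fraction is attainable. For every $\alpha>0$ there are independent priors over sub-additive valuations on $m$ items for which every $\alpha$-approximate BIC mechanism makes $2^{\Omega(m)}$ value and demand queries. The bound holds for a constant number of agents, for mechanisms that know the prior, and for approximate BIC. It has a computational counterpart. Unless $\mathsf{NP}=\mathsf{RP}$, no polynomial-time BIC mechanism achieves a constant approximation, even when each valuation has a short description from which demand queries can be answered in polynomial time. Thus Bayesian mechanism design is harder than algorithm design, by an unbounded factor, in the standard model of combinatorial auctions.
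\end{abstract}

\section{Introduction}

This paper is about the computational cost of incentives when the agents' valuations are multi-dimensional and drawn from known distributions.

Consider a regulator who sells $m$ spectrum licenses to a few carriers. Each carrier has a sub-additive valuation over bundles of licenses. The regulator learns about it through \emph{demand queries}: it announces a price for each license, and the carrier names its favorite bundle. If the carriers answer honestly, Feige's algorithm \cite{Fei09} obtains essentially half of the optimal welfare in polynomial time. But the carriers are strategic. The regulator has a prior over their valuations, and it would be content with a mechanism in which honesty is a Bayes-Nash equilibrium. This is an instance of the central question of the area:
\begin{quote}
\emph{Given independent priors, can an efficient Bayesian incentive compatible mechanism do as well as an efficient algorithm?}
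\end{quote}

\paragraph{Priors with large support.}
The known answers are positive. Hartline and Lucier \cite{HL10} converted any single-parameter algorithm into a Bayesian incentive compatible (BIC) mechanism with nearly the same welfare. Bei and Huang \cite{BH11} and Hartline, Kleinberg and Malekian \cite{HKM11} did so for multi-parameter problems, and Dughmi et al.\ \cite{DHKN17} gave an exactly BIC reduction from samples. The main application in \cite{BH11} is a $(\frac12-\epsilon)$-approximate, $\epsilon v_{max}$-BIC mechanism for sub-additive agents, where $v_{max}$ is the largest possible value.

The running time of these multi-parameter reductions grows with the size of the type space, such as the support size $\ell$ of the priors. In a combinatorial auction $\ell$ is typically exponential in $m$. For fractionally sub-additive agents the dependence on $\ell$ can be removed, since posted prices achieve $\frac12$ \cite{FGL15} and even $1-\frac1e$ \cite{EHKS18}. For sub-additive agents with general priors, the best ratio known for an efficient mechanism is $\Omega(1/\log\log m)$ \cite{DKL20}. No lower bound excluded the ratio $\frac12$.

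\paragraph{Our results and technique.}
We show that no constant ratio is possible.

\begin{theorem}\label{thm:query}
For every $\alpha\in(0,1)$ there are constants $n$ and $\epsilon=\Theta(\alpha^2)$ with the following property. For infinitely many $m$ there is a combinatorial auction with $m$ items, $n$ sub-additive agents, and independent priors of support size $\ell\le 2^{O(m)}$, in which every $\alpha$-approximate $\epsilon v_{max}$-BIC mechanism makes $2^{\Omega(m)}$ value and demand queries in expectation. The constants in the exponents depend only on $\alpha$.
\end{theorem}

The number of queries is $\ell^{\Omega(1)}$, so the polynomial dependence on $\ell$ in \cite{BH11} is necessary for its own main application. The mechanism may know the prior and use unbounded computation. Its payments are unrestricted, and it need not be individually rational. Truthful-in-expectation mechanisms and sequential item pricing are special cases.

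One might hope to escape by asking each agent for a description of its valuation. This does not help either.

\begin{theorem}\label{thm:np}
For every $\alpha\in(0,1)$ there are constants $n$ and $\epsilon=\Theta(\alpha^2)$, and for each integer $d\ge3$ a combinatorial auction with $n$ sub-additive agents and independent priors, such that:
\begin{enumerate}
\item The number of items and the length of each valuation's description are polynomial in $d$. The priors can be sampled in polynomial time. Value and demand queries can be answered from a description in polynomial time.
\item Unless $\mathsf{NP}=\mathsf{RP}$, no randomized polynomial-time mechanism that receives the descriptions is $\alpha$-approximate and $\epsilon v_{max}$-BIC for all large $d$.
\end{enumerate}
\end{theorem}

Feige's algorithm runs in polynomial time on these auctions. To our knowledge, these are the first separations between BIC mechanisms and algorithms for welfare maximization in combinatorial auctions with demand queries.

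The proof has two parts. The first reduces the problem to a finite object that we call a \emph{gadget}. A gadget gives each agent two random valuations $u\le\bar u$. At any fixed item prices they yield almost the same expected utility. Yet every allocation of high welfare must use bundles on which $\bar u$ exceeds $u$. From many copies of a gadget we build a valuation resembling $u$, and plant inside it a valuation resembling $\bar u$, which demand queries do not detect. If the mechanism has high welfare, an agent of the planted type gains by misreporting.

The second part constructs the gadget. Constant-factor rounding for sub-additive agents relies on bundles that are tailored to one another. We arrange that an agent facing item prices always has a near-optimal bundle of a special form, and that bundles of this form cannot be tailored to one another in a cycle. We then define a sub-additive function under which, in any such acyclic allocation, almost all bundles have low value. Both steps use digraphs of large girth in which every small set of vertices is dominated.

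The results have two limitations. The ratio $\alpha$ tends to zero very slowly as a function of $m$, and we do not determine its rate. The obstacle is also not one of communication. Equilibria of simultaneous first-price auctions achieve half of the optimal welfare \cite{FFGL13}, so up to discretization there is a BIC mechanism that needs only one bid per item from each agent.

\paragraph{Related work.}
The closest result is by Gergatsouli, Lucier and Tzamos \cite{GLT19}. They proved that black-box BIC reductions need exponentially many calls to the algorithm, even for one additive agent. Their bound, like that of \cite{CIL12} for dominant strategies, relies on the mechanism not knowing the feasibility constraint. It does not restrict mechanisms designed for a known problem such as combinatorial auctions. We share with \cite{GLT19} the idea of violating the matching characterization of incentive compatibility \cite{Roc87,BH11,HKM11} at a type that the mechanism cannot recognize.

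In the prior-free setting, Dobzinski \cite{Dob11} and Dughmi and Vondr\'ak \cite{DV11} proved lower bounds for sub-modular agents and \emph{value} queries, by hiding an agent's best option in its menu. Dobzinski and Vondr\'ak \cite{DV12} turned such bounds into computational hardness using list-decodable codes, and Theorem~\ref{thm:np} uses codes in the same way. These bounds cannot extend to BIC mechanisms with demand queries, because posted prices achieve a constant ratio for sub-modular agents. Assadi et al.\ \cite{AKSW20} proved a constant-factor communication gap between prior-free truthful mechanisms and algorithms. The best published prior-free ratio that we know for sub-additive agents is $\Omega(1/(\log\log m)^3)$ \cite{AKS21}.

Correa and Cristi \cite{CC23} proved a constant-factor prophet inequality for sub-additive agents. It can be made truthful with bundle prices \cite{BHK24}, but not efficiently. MacRury et al.\ \cite{MNP26} recently gave an efficient online algorithm with ratio $\frac16-\epsilon$, from samples and demand queries, and the ratio has been improved to $\frac14-\epsilon$ \cite{Quarter26}. Theorem~\ref{thm:query} shows that such algorithms cannot be made BIC while staying efficient and keeping a constant ratio. Our lower bound on the optimal welfare (Lemma~\ref{lem:opt}) is Feige's rounding in the recursive form of \cite{MNP26}. Sub-additive functions defined by covering numbers appear in \cite{Fei09,EFN19}.

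\section{Preliminaries}

\subsection{Notations.}

We write $[n]=\{1,\dots,n\}$. A \emph{valuation} is a monotone set function $v$ with $v(\emptyset)=0$. It is \emph{sub-additive} if $v(S\cup S')\le v(S)+v(S')$ for all $S,S'$. Sums and maxima of sub-additive valuations are sub-additive. For item prices $p$ with entries in $[0,\infty]$, let
$$D(v,p)=\max_S\,\{v(S)-p(S)\}.$$
The maximizers are the \emph{demanded} bundles. Let $p^S$ be $0$ on $S$ and $\infty$ elsewhere, so that $D(v,p^S)=v(S)$.

\subsection{Model and definitions.}

There are $n$ agents. Agent $i$ has a type, drawn independently from a public prior of finite support, and the type determines its valuation. A mechanism is a randomized procedure that allocates disjoint bundles and charges payments. Let $\OPT$ be the expected optimal welfare. A mechanism is \emph{$\alpha$-approximate} if its expected welfare under truthful reports is at least $\alpha\,\OPT$.

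Suppose agent $i$ reports type $t$ and the others report truthfully. Let $X_i(t)$ be its random bundle and $P_i(t)$ its expected payment, which is a real number.

\begin{definition}
A mechanism is \emph{$\epsilon v_{max}$-BIC} if for every agent $i$ and all types $t,t'$ in the support of its prior, with $v_t$ the valuation of $t$,
$$\E[v_t(X_i(t))]-P_i(t)\ \ge\ \E[v_t(X_i(t'))]-P_i(t')-\epsilon v_{max}.$$
\end{definition}

In Theorem~\ref{thm:query} the mechanism accesses the reported valuations only by queries. A value query $S$ returns $v(S)$. A demand query $p$ returns the first demanded bundle in a fixed order of the bundles. In Theorem~\ref{thm:np} a type is a string, and the mechanism reads it.

\subsection{Tools.}

We use the uniform measure on a product space $[n]^\Lambda$, and $\|\cdot\|$ denotes its $L^2$ norm. Let $f=\sum_{A\subseteq\Lambda}f_A$ be the orthogonal (Efron--Stein) decomposition of a function \cite[Chapter 8]{OD14}. Let $\E_rf$ be the average of $f$ over coordinate $r$. The \emph{influence} of $r$ is
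$$\Inf_r(f)=\|f-\E_rf\|^2=\sum_{A\ni r}\|f_A\|^2.$$
A \emph{$\sigma$-noisy copy} $\tilde z$ of a point $z$ resamples each coordinate independently with probability $\sigma$. The noise operator is $N_\sigma f(z)=\E[f(\tilde z)]$. It multiplies $f_A$ by $(1-\sigma)^{|A|}$. We write $N=N_{1/2}$. Since $k4^{-k}\le\frac14$ for all integers $k\ge0$, every $f$ with $|f|\le1$ satisfies
\begin{equation}\label{eq:noise}
\sum_r\Inf_r(Nf)\le1,\qquad \E\big[(Nf(z)-Nf(\tilde z))^2\big]\le\sigma,
\end{equation}
where $z$ is uniform and $\tilde z$ is a $\sigma$-noisy copy of it.

We cite two further results. The first builds on a theorem of Haight \cite{Hai73}.

\begin{fact}[Anbalagan et al.\ \cite{AHL15}]\label{fact:digraph}
For all $k,l$ there is a finite digraph with no directed cycle of length at most $k$, in which every set of at most $l$ vertices is \emph{dominated}: some vertex has an arc to each of its members.
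\end{fact}

\begin{fact}[Guruswami and Sudan \cite{GS00}]\label{fact:code}
Fix a prime power $q$ and $\epsilon'>0$. There are polynomial-time computable codes $\Enc:\{0,1\}^d\to\mathbb{F}_q^{\,g}$ with $g=\mathrm{poly}(d)$, and a polynomial-time algorithm that, given a word, lists all messages whose codewords agree with it in at least $(\frac1q+\epsilon')g$ positions.
\end{fact}

\section{Constraining BIC mechanisms via gadgets}\label{sec:lift}

In this section we define gadgets and show that they force a good BIC mechanism to find planted bundles. Section~\ref{sec:gadget} constructs the gadgets, and Section~\ref{sec:app} shows that planted bundles are hard to find.

\subsection{Gadgets.}

\begin{definition}
Let $K\ge2$ be an integer and $\zeta>0$. A \emph{$(K,\zeta)$-gadget} consists of $n$ agents, a finite set $M$ of items, a set $\Theta$ whose size is a power of two, and rational-valued sub-additive valuations $u_{i,\theta}\le\bar u_{i,\theta}$ on $M$ for $i\in[n]$ and $\theta\in\Theta$. All of them give $M$ the value $K+2$, and they satisfy:
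\begin{itemize}
\item[(G1)] For independent uniform $\theta_1,\dots,\theta_n$, the expected optimal welfare of $(u_{i,\theta_i})_i$ is at least $(K+2)n/2$.
\item[(G2)] For all $\theta_1,\dots,\theta_n$ and all disjoint bundles $S_1,\dots,S_n$,
$$\sum_i u_{i,\theta_i}(S_i)\ \le\ 4n+K\sum_i(\bar u_{i,\theta_i}-u_{i,\theta_i})(S_i).$$
\item[(G3)] For every $i$, all prices $p$, and uniform $\theta$,
$$\E_\theta[D(\bar u_{i,\theta},p)]\ \le\ \E_\theta[D(u_{i,\theta},p)]+\zeta.$$
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:gadget}
A $(K,\zeta)$-gadget exists for every $K\ge2$ and $\zeta>0$.
\end{proposition}

\subsection{Plain and planted types.}

Given $\alpha$, let $K=\lceil10/\alpha\rceil$. Let $\epsilon$ be the largest power of two that is at most $1/(8K(K+2))$, and let $\zeta=\epsilon^2/2$. Fix a $(K,\zeta)$-gadget, and identify $\Theta$ with the additive group of $\mathbb{F}_q$.

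The auction has $g$ disjoint copies of $M$. We write $S_k$ and $p_k$ for the restrictions of a bundle and of a price vector to copy $k$. We omit the agent's index when it is fixed. For $w\in\Theta^g$ let
$$U_w(S)=\max_{j\in\Theta}\sum_{k=1}^g u_{w_k+j}(S_k),\qquad
\bar U_w(S)=\max_{j\in\Theta}\sum_{k=1}^g\bar u_{w_k+j}(S_k).$$
A \emph{plain} type is a vector $w$. A \emph{planted} type specifies a vector $w$ and a possibly empty set $W\subseteq\Theta^g$. Their valuations are
$$v_w=\max\big\{\epsilon g\cdot\one[S\ne\emptyset],\ U_w\big\},\qquad
v_{w,W}=\max\big\{v_w,\ \max_{w'\in W}(1-\epsilon)\bar U_{w'}\big\}.$$
They are sub-additive, and $v_{max}=(K+2)g$.

Call a prior \emph{admissible} if each agent independently is plain with probability $1-\epsilon$ and planted otherwise, with $w$ uniform in both cases. Every type values $S$ at $\sum_ku_{w_k}(S_k)$ or more. So (G1) gives, for any admissible prior,
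\begin{equation}\label{eq:opt}
\OPT\ \ge\ (K+2)ng/2\ >\ 5ng/\alpha.
\end{equation}

Let $\avg(p)=\sum_k\E_\theta[D(\bar u_\theta,p_k)]$. We say that $p$ \emph{exposes} $w'$ if
$$D(\bar U_{w'},p)>\avg(p)+\zeta g.$$
The next lemma shows that a query is affected only by the vectors that it exposes.

\begin{lemma}\label{lem:hide}
Let $W(p)$ be the set of vectors in $W$ that $p$ exposes. Then $v_{w,W}$ and $v_{w,W(p)}$ have the same demanded bundles at $p$, and the same maximum utility. In particular, $v_{w,W}(S)=v_{w,W(p^S)}(S)$ for every $S$.
\end{lemma}

\begin{proof}
For uniform $j$, each $w_k+j$ is uniform. A maximum is at least an average, so by (G3),
$$D(v_w,p)\ \ge\ \max_j\sum_kD(u_{w_k+j},p_k)\ \ge\ \sum_k\E_\theta[D(u_\theta,p_k)]\ \ge\ \avg(p)-\zeta g.$$
Suppose the two valuations differ at $S$. Then $v_{w,W}(S)=(1-\epsilon)\bar U_{w'}(S)>v_w(S)$ for some $w'$ that $p$ does not expose. So $S$ is nonempty and $\bar U_{w'}(S)>\epsilon g$. Therefore
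$$v_{w,W}(S)-p(S)\ <\ D(\bar U_{w'},p)-\epsilon^2g\ \le\ \avg(p)-\zeta g\ \le\ D(v_w,p).$$
Both valuations are at least $v_w$, so $S$ is demanded under neither. They agree on all other bundles.
\end{proof}

\subsection{A good mechanism finds planted bundles.}

A bundle $S$ is a \emph{witness} for a planted type $(w,W)$ if $v_{w,W}(S)>v_w(S)$.

\begin{lemma}\label{lem:ic}
Fix an admissible prior and an $\alpha$-approximate $\epsilon v_{max}$-BIC mechanism. Let $t=(w,W)$ be a random planted type that always lies in the support of every agent's prior, and let $w'$ be a random element of $W$. Suppose that $w$ is uniform and $w'$ is uniform. Then for some agent $i$, the bundle $X_i(t)$ is a witness for $t$ with probability more than $\epsilon$.
\end{lemma}

\begin{proof}
Suppose not, and fix an agent. For each outcome of $(t,w')$ we use two incentive constraints: type $w$ against the report $t$, and type $t$ against the report $w'$. They read
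\begin{align*}
\E[v_w(X(w))]-P(w)&\ \ge\ \E[v_w(X(t))]-P(t)-\epsilon v_{max},\\
\E[v_t(X(t))]-P(t)&\ \ge\ \E[v_t(X(w'))]-P(w')-\epsilon v_{max}.
\end{align*}
Add them and average over $(t,w')$. All payments cancel, because $w$ and $w'$ have the same distribution. We get
$$\E[v_t(X(w'))]\ \le\ \E[v_w(X(w))]+\E[(v_t-v_w)(X(t))]+2\epsilon v_{max}.$$
The middle term on the right is at most $\epsilon v_{max}$ by our assumption. We also have $v_t\ge\bar U_{w'}-\epsilon v_{max}$ and $v_w\le U_w+\epsilon v_{max}$. Hence, for uniform $w$,
\begin{equation}\label{eq:gap}
\E[(\bar U_w-U_w)(X(w))]\ \le\ 5\epsilon v_{max}.
\end{equation}

Now fix any profile of types and any allocation $(S_i)_i$. For each plain agent $i$, with type $w_i$, take a shift $j_i$ that attains $U_{i,w_i}(S_i)$. Apply (G2) in each copy $k$ with $\theta_i=w_{i,k}+j_i$, giving the planted agents empty bundles. Since $\bar U_{i,w_i}(S_i)$ is at least its value at the shift $j_i$, summing over $k$ gives
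$$\sum_{i\text{ plain}}U_{i,w_i}(S_i)\ \le\ 4ng+K\sum_{i\text{ plain}}(\bar U_{i,w_i}-U_{i,w_i})(S_i).$$
Replacing $U$ by $v$ adds at most $\epsilon nv_{max}$. The planted agents contribute at most $\epsilon nv_{max}$ in expectation. By \eqref{eq:gap}, the expected welfare is at most
$$4ng+(5K+2)\epsilon nv_{max}\ \le\ 4ng+6K(K+2)\epsilon ng\ \le\ 5ng.$$
By \eqref{eq:opt}, the mechanism is not $\alpha$-approximate.
\end{proof}

\section{Construction of the gadget}\label{sec:gadget}

This section proves Proposition~\ref{prop:gadget}.

\subsection{Main ideas.}

Items are the points of a large product space. An agent wants the items in which one of its coordinates has a given value. It is indifferent among several coordinates, one for each vertex of the digraph of Fact~\ref{fact:digraph}.

After smoothing, a bundle depends noticeably on only boundedly many other coordinates. We call the bundle \emph{tame} if the vertex of the agent's chosen coordinate has arcs to the vertices of all of them. The valuation $u$ adds a bonus to tame bundles, and $\bar u$ adds it to all bundles. A fixed price vector cannot distinguish between most coordinates. So an agent can move any demanded bundle to a dominating vertex at almost no cost, which gives (G3).

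The digraph has no short cycles. Therefore the bundles in a tame allocation can be ordered so that none of them depends on the coordinate chosen by a later agent. We call the typical bundles of such allocations \emph{small}. The heart of the construction is that no $K$ small bundles cover what an agent wants, even if they come from $K$ different allocations. So we can value a bundle by the number of small bundles needed to cover it, which gives (G2).

\subsection{Items, profiles and chains.}

\paragraph{Parameters.}
Let $\delta=1/(2K)$, $c=8K^2$, $T=c^{K+1}$ and $\mu_0=4^{-K}$. For $0\le t<T$ let
$$\tau_t=\frac{\mu_t}{4K},\qquad \eta_t=\frac{\tau_t}{4KT},\qquad \mu_{t+1}=\frac{\eta_t\mu_t}{8T}.$$
Let $L=8K/\mu_T$. Let $n$ be a power of two with $n\ge2T/\eta_{T-1}$. Then $n\ge2K$, and $\eta_tn\ge2T$ for all $t<T$. Choose $\kappa\in(0,1)$ so small that, with $\xi=16\kappa^2$,
\begin{equation}\label{eq:kappa}
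6\kappa L\le\zeta,\qquad (Kn)^2\cdot2n\xi\cdot(2T/\delta)^2\le\mu_T/4.
\end{equation}
By Fact~\ref{fact:digraph}, fix a digraph with no directed cycle of length at most $nK$, in which every set of at most $1/\kappa^2$ vertices is dominated. In particular it has no loops. We call its vertices \emph{blocks} and denote their set by $B$. Finally, let $R$ be a power of two that is sufficiently large in terms of $K$, $n$ and $\kappa$. The two requirements on $R$ appear in the proof of Lemma~\ref{lem:demand}.

\paragraph{Items.}
The set of coordinates is $\Lambda=[n]\times B\times[R]$, and the set of items is $M=[n]^\Lambda$. The coordinate $r=(i,\beta,\rho)$ lies in the block $\bl(r)=\beta$. A \emph{label} is a pair $x=(r,a)$ with $r\in\Lambda$ and $a\in[n]$, and its block is $\bl(x)=\bl(r)$. An item $\omega$ \emph{carries} $x$ if $\omega_r=a$. Let $C_x$ be the set of items that carry $x$. Let $\omega^x$ be $\omega$ with coordinate $r$ set to $a$, and write $f^x(\omega)=f(\omega^x)$.

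The \emph{profile} of a bundle $S$ at the label $x$ is the function
$$h_{x,S}=N\big((\one_S)^x\big):M\to[0,1].$$
It depends only on $S\cap C_x$, and it does not depend on the coordinate of $x$. It is monotone in $S$, and $h_{x,S\cup S'}\le h_{x,S}+h_{x,S'}$.

\begin{definition}
A pair $(x,S)$ is \emph{tame} if $\Inf_r(h_{x,S})\le\xi$ for every coordinate $r$ such that there is no arc from $\bl(x)$ to $\bl(r)$.

A \emph{chain} is a sequence $(x_1,S_1),\dots,(x_s,S_s)$ of tame pairs, with $0\le s\le n$, such that:
\begin{itemize}
\item the labels have distinct coordinates, and the bundles are pairwise disjoint;
\item for $k<l$ there is no directed walk of length between $1$ and $K$ from $\bl(x_k)$ to $\bl(x_l)$.
\end{itemize}
\end{definition}

Write $h_k=h_{x_k,S_k}$ for the profiles of a chain. Disjointness gives $\sum_k\one_{C_{x_k}}\cdot(\one_{S_k})^{x_k}\le1$. The two factors in each term depend on disjoint sets of coordinates, so $N$ acts on them separately. Moreover $N\one_{C_x}\ge\frac12\one_{C_x}$. Applying $N$, we obtain for every item $\omega$
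\begin{equation}\label{eq:pack}
\sum_{k:\ \omega\text{ carries }x_k}h_k(\omega)\ \le\ 2.
\end{equation}

\subsection{Small profiles.}

Fix a chain $\mathcal{C}$ of length $s$ and an item $\omega$. An index $k$ is \emph{open} at $\omega$ if $h_k(\omega)\ge\delta$. It is \emph{late} at $\omega$ if $\omega$ carries none of $x_k,\dots,x_s$. Let $o_{\mathcal{C}}(\omega)$ be the number of indices that are both open and late.

\begin{definition}
A profile $h$ is \emph{small} if there is a chain $\mathcal{C}$ such that, for every $0\le t<T$,
\begin{equation}\label{eq:small}
\Prob_\omega\big[h(\omega)\ge\delta\text{ and }o_{\mathcal{C}}(\omega)<\eta_tn\big]\ \le\ \tau_t.
\end{equation}
\end{definition}

The zero profile is small, by the empty chain.

\begin{lemma}\label{lem:most}
In a chain of length $n$, at most $n/K$ of the profiles $h_1,\dots,h_n$ are not small.
\end{lemma}

\begin{proof}
We test $h_i$ against the chain $\mathcal{C}_i$ formed by the first $i-1$ pairs. Fix $t$ and $\omega$. Cut the sequence $1,\dots,n$ into pieces, with one cut after each $k$ such that $\omega$ carries $x_k$. The late indices of $\mathcal{C}_i$ are exactly the indices that precede $i$ in its piece. So the event in \eqref{eq:small} holds for $(h_i,\mathcal{C}_i)$ only if $i$ is among the first $\lceil\eta_tn\rceil\le2\eta_tn$ open indices of its piece.

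A uniform item carries one of the $n$ labels in expectation, so the expected number of pieces is at most $2$. Hence the probabilities in \eqref{eq:small} sum over $i$ to at most $4\eta_tn$. At most $4\eta_tn/\tau_t=n/(KT)$ of them exceed $\tau_t$. Summing over the $T$ values of $t$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:cover}
For any small profiles $h^1,\dots,h^K$,
$$\Prob_\omega\big[h^b(\omega)<\delta\text{ for all }b\big]\ \ge\ \mu_T/4.$$
\end{lemma}

\begin{proof}
Let $\mathcal{C}^b$ be a chain for which $h^b$ satisfies \eqref{eq:small}. Denote its labels by $x^b_k$ and its profiles by $h^b_k$. Let $Y$ be the set of all labels in the $K$ chains, so that $|Y|\le Kn$.

Call an item $\omega$ \emph{stable} if
$$|h^b_k(\omega^y)-h^b_k(\omega)|\le\delta/(2T)$$
for all $b$, $k$ and $y\in Y$ such that there is no arc from $\bl(x^b_k)$ to $\bl(y)$. For any function $h$ and label $y=(r,a)$,
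$$\|h^y-h\|^2\ \le\ \sum_{a'\in[n]}\|h^{(r,a')}-h\|^2\ =\ 2n\,\Inf_r(h).$$
By tameness, Markov's inequality and \eqref{eq:kappa}, the unstable items have measure at most $\mu_T/4$.

A \emph{run} of length $t$ is a sequence of items $\omega^0,\dots,\omega^t$ together with labels $y_j=x^{b_j}_{k_j}$ for $1\le j\le t$, such that:
\begin{itemize}
\item $\omega^0$ carries no label of $Y$, and $\omega^j=(\omega^{j-1})^{y_j}$;
\item $\omega^{j-1}$ is stable, and $k_j$ is open and late at $\omega^{j-1}$ in the chain $\mathcal{C}^{b_j}$;
\item the labels $y_1,\dots,y_t$ have distinct coordinates.
\end{itemize}
The labels of $Y$ that $\omega^j$ carries are exactly $y_1,\dots,y_j$. By lateness, if $j<j'$ and $b_j=b_{j'}$, then $k_j<k_{j'}$.

\paragraph{There is no run of length $T$.}
Consider such a run. Call step $j$ \emph{alive at time $t\ge j$} if there is no arc from $\bl(y_j)$ to any of $\bl(y_{j+1}),\dots,\bl(y_t)$. There is no arc from $\bl(y_j)$ to itself either. So by stability, an alive step satisfies
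$$h^{b_j}_{k_j}(\omega^t)\ \ge\ \delta-T\cdot\delta/(2T)\ =\ \delta/2.$$
The item $\omega^t$ carries $y_j$. By \eqref{eq:pack}, each chain has at most $4/\delta$ alive steps. Hence at most $4K/\delta=c$ steps are alive at any time.

Define a forest on the steps. The parent of $j$ is the first $j'>j$ with an arc from $\bl(y_j)$ to $\bl(y_{j'})$, if there is one. The roots are alive at time $T$, and the children of $j'$ are alive at time $j'-1$. So there are at most $c$ roots, and each step has at most $c$ children.

Suppose a path toward a root contains $K+1$ consecutive steps. Two of them, $j<j'$, belong to the same chain. Then $k_j<k_{j'}$, and there is a directed walk of length between $1$ and $K$ from $\bl(y_j)$ to $\bl(y_{j'})$. This contradicts the definition of a chain. So the forest has at most $c+c^2+\dots+c^K<T$ vertices, which is a contradiction.

\paragraph{If the lemma fails, there is a run of length $T$.}
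Let $Z_t$ be the set of final items of runs of length $t$. We show by induction that $Z_t$ has measure at least $\mu_t$.

Suppose $e_r$ labels of $Y$ have coordinate $r$. Then $e_r\le K\le n/2$ and $\sum_re_r\le Kn$. Since $1-z\ge4^{-z}$ on $[0,\frac12]$, the measure of $Z_0$ is $\prod_r(1-e_r/n)\ge4^{-K}=\mu_0$.

Now let $t<T$. Remove three sets from $Z_t$:
\begin{itemize}
\item the unstable items;
\item the items where all $h^b$ are below $\delta$;
\item the items in one of the $K$ events \eqref{eq:small} for this value of $t$.
\end{itemize}
Each set has measure at most $\mu_t/4$, the second because the lemma is assumed to fail. So measure at least $\mu_t/4$ remains.

A remaining item $\omega$ has $h^b(\omega)\ge\delta$ for some $b$, and hence $o_{\mathcal{C}^b}(\omega)\ge\eta_tn$. At most $t$ of these open and late indices use a coordinate that already occurs in a given run ending at $\omega$. The others extend the run to at least $\eta_tn/2$ distinct items of $Z_{t+1}$. Conversely, an item of $Z_{t+1}$ carries exactly $t+1$ labels of $Y$, so it arises in this way from at most $(t+1)n\le Tn$ items. Thus $Z_{t+1}$ has measure at least
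$$\frac{\mu_t}{4}\cdot\frac{\eta_tn/2}{Tn}=\mu_{t+1}.$$
In particular $Z_T$ is nonempty, which we have shown to be impossible.
\end{proof}

\subsection{The valuations.}

For $h:M\to[0,\infty)$, let $\Phi(h)$ be the minimum of $K$ and of all the quantities
$$k+L\cdot\E_\omega\big[\big(h-h^1-\dots-h^k\big)^+\big],\qquad k\ge0,\quad h^1,\dots,h^k\text{ small}.$$
Directly from the definition, $\Phi$ is monotone, $\Phi(0)=0$, and
$$\Phi(h+h')\le\Phi(h)+\Phi(h'),\qquad|\Phi(h)-\Phi(h')|\le L\|h-h'\|_1.$$
A small profile $h$ has $\Phi(h)\le1$. There are finitely many profiles and they are rational-valued, so $\Phi$ is rational on profiles.

We also have $\Phi(1)=K$. Indeed, pad any $k<K$ small profiles with zero profiles. By Lemma~\ref{lem:cover} their sum is at most $\frac12$ on a set of measure $\mu_T/4$, and $L\mu_T/8=K$.

Let $\Theta=[R]\times[n]$. Agent $i$ with $\theta=(\rho,a)$ has one label $x_\beta=((i,\beta,\rho),a)$ in each block $\beta$. Define
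$$F(S)=\max_\beta\Phi(h_{x_\beta,S}),\qquad
F_0(S)=\max\big\{\Phi(h_{x_\beta,S'}):\ \beta\in B,\ S'\subseteq S,\ (x_\beta,S')\text{ tame}\big\}.$$
The empty bundle is tame at every label, so $0\le F_0\le F\le K$. Both functions are monotone, and $F$ is sub-additive. For nonempty $S$ let
$$\bar u_{i,\theta}(S)=2+F(S),\qquad u_{i,\theta}(S)=2+\max\{F(S)-1,\ F_0(S)\},$$
and let both be $0$ on the empty bundle.

Clearly $\bar u$ is sub-additive and $u\le\bar u$. The valuation $u$ is sub-additive too, since for nonempty $S$ and $S'$,
$$u(S\cup S')\ \le\ 2+F(S)+F(S')\ \le\ u(S)+u(S').$$
The pair $(x_\beta,C_{x_\beta})$ has the constant profile $1$, so it is tame. Therefore $u(C_{x_\beta})=u(M)=\bar u(M)=K+2$. It remains to verify the three properties.

\begin{lemma}\label{lem:opt}
Property (G1) holds.
\end{lemma}

\begin{proof}
Fix a block $\beta$, and let $C_i$ be the set of items that carry agent $i$'s label in that block. The sets $C_i$ are independent, each contains a given item with probability $1/n$, and $u_{i,\theta_i}(C_i)=K+2$.

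Define random score vectors by $H^0=0$ and
$$H^{t+1}(\omega)=\max\{1+H^t_i(\omega):\ \omega\in C_i\},$$
where the maximum of the empty set is $0$. Here $H^t_1,\dots,H^t_n$ are independent copies of $H^t$, independent of the $\theta_i$. All the $H^t$ can be realized on one infinite $n$-ary tree, whose $i$-th edge below each vertex holds a fresh copy of $C_i$. Then $H^t(\omega)$ is the height, truncated at $t$, of the root's component among the edges whose sets contain $\omega$. This component is a Galton--Watson tree with offspring law $\mathrm{Bin}(n,1/n)$, so it is finite almost surely. As $M$ is finite, the total variation distance between $H^t$ and $H^{t+1}$ tends to $0$.

Give each item to an agent that attains the maximum in $H^{t+1}$. Let $H'$ be $H^{t+1}$ recomputed with a fresh copy of $(C_i,H^t_i)$. Agent $i$ receives every $\omega\in C_i$ with $H^t_i(\omega)\ge H'(\omega)$. The vectors $H^t_i$ and $H'$ are independent of each other and of $\theta_i$, and their laws are at distance $o(1)$. The sets $C_i\cap\{H^t_i\ge H'\}$ and $C_i\cap\{H'\ge H^t_i\}$ cover $C_i$. By symmetry and sub-additivity, agent $i$ gets expected value at least $(K+2)/2-o(1)$. Now let $t\to\infty$.
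\end{proof}

\begin{lemma}
Property (G2) holds.
\end{lemma}

\begin{proof}
For nonempty $S$ we have $(\bar u-u)(S)=\min\{1,F(S)-F_0(S)\}$. Since $F-F_0\le K$, every bundle satisfies
$$u(S)\ \le\ 2+F(S)\ \le\ 2+F_0(S)+K(\bar u-u)(S).$$
So it suffices to show that the values $F_0(S_i)$ of the $n$ agents sum to at most $2n$.

Choose for each agent a tame pair $(x_i,S_i')$ that attains $F_0(S_i)$. The labels have distinct coordinates, and the bundles are disjoint. Write $i\to j$ if there is a directed walk of length between $1$ and $K$ from $\bl(x_i)$ to $\bl(x_j)$. A cycle of this relation would give a directed cycle of length at most $nK$ in the digraph. So the agents can be ordered with every arrow pointing to an earlier agent, and in this order the pairs form a chain. By Lemma~\ref{lem:most}, the sum is at most $n\cdot1+(n/K)\cdot K=2n$.
\end{proof}

\subsection{Moving a demanded bundle to a dominating block.}

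\begin{lemma}\label{lem:demand}
Property (G3) holds.
\end{lemma}

\begin{proof}
Fix the agent $i$ and the prices $p$. Let
$$\Pi=\frac{K+2}{\kappa},\qquad J=\frac{\Pi}{\kappa}+2,\qquad\sigma=\frac{\kappa^4}{16},\qquad\nu=\frac{\kappa^2}{4(K+2)}.$$
We require that $R\ge4nJ/(\sigma\nu^2\kappa)$ and $(3/4)^{R-1}\le\kappa^3$.

Throughout, $z$ is a uniform item and $\tilde z$ is a $\sigma$-noisy copy of it. Let $\pi(\omega)=p(\omega)|M|/n$. For $S\subseteq C_x$ we then have $p(S)=\E[\one_S(z^x)\,\pi(z^x)]$. The \emph{level} $\lambda(\omega)$ of an item is $\lfloor\pi(\omega)/\kappa\rfloor$ if $\pi(\omega)\le\Pi$, and $\infty$ otherwise. There are at most $J$ levels.

\paragraph{Most coordinates look alike.}
Let $\mathcal{P}$ be the law of $(\tilde z,\lambda(z))$, and let $\mathcal{P}_x$ be the law of $(\tilde z,\lambda(z^x))$. Call a coordinate \emph{quiet} if $\|\mathcal{P}_x-\mathcal{P}\|_1\le\nu$ for every label $x$ on it.

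Let $f_j$ be the indicator of level $j$. The pair $(z,\tilde z)$ is exchangeable, so
$$\|\mathcal{P}_x-\mathcal{P}\|_1=\sum_j\|N_\sigma(f_j^x-f_j)\|_1.$$
Let $\chi_{r,j}=\sum_{A\ni r}(1-\sigma)^{|A|-1}(f_j)_A$. This is $f_j-\E_rf_j$ with noise applied to all coordinates except $r$. For $x=(r,a)$,
$$N_\sigma(f_j^x-f_j)=\chi_{r,j}^x-(1-\sigma)\chi_{r,j}.$$
The right side has norm at most $2\sqrt n\,\|\chi_{r,j}\|$. With $I_r=\sum_j\|\chi_{r,j}\|^2$, the Cauchy--Schwarz inequality gives $\|\mathcal{P}_x-\mathcal{P}\|_1\le2\sqrt{nJI_r}$.

Since $k(1-\sigma)^{k-1}\le1/\sigma$ and $\sum_j\|f_j\|^2=1$, we have $\sum_rI_r\le1/\sigma$. So at most $4nJ/(\sigma\nu^2)\le\kappa R$ coordinates are not quiet. With probability at least $1-\kappa$ over $\theta$, all the labels $x_\beta$ therefore lie on quiet coordinates. Fix such a $\theta$. We show that
\begin{equation}\label{eq:goal}
D(u_{i,\theta},p)\ \ge\ D(\bar u_{i,\theta},p)-\kappa(5L+K+4).
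\end{equation}
Each of the other values of $\theta$ loses at most $K+2$. So \eqref{eq:goal} gives (G3) with error $\kappa(5L+2K+6)\le6\kappa L\le\zeta$.

\paragraph{Choosing the new block.}
We may assume that $D(\bar u,p)>0$. Let $S^*$ be a demanded bundle for $\bar u$. It is nonempty, and $p(S^*)\le K+2$. Let $x=x_\beta$ attain $F(S^*)$. Set aside one item $\omega^*\in S^*$, and let $S$ consist of the items of $(S^*\setminus\{\omega^*\})\cap C_x$ that have finite level.

By Markov's inequality, the items of $S^*\cap C_x$ of infinite level form at most a $\kappa$ fraction of $C_x$. A single item is also at most a $\kappa$ fraction of $C_x$. So $h=h_{x,S}$ satisfies
\begin{equation}\label{eq:trim}
\Phi(h)\ \ge\ F(S^*)-2\kappa L.
\end{equation}
By \eqref{eq:noise}, at most $1/\kappa^2$ coordinates have $\Inf_r(h)>\kappa^2$. Let $\beta'$ dominate their blocks, and let $x'=x_{\beta'}=(r',a)$. Then
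\begin{equation}\label{eq:dom}
\Inf_r(h)\le\kappa^2\quad\text{whenever there is no arc from $\beta'$ to $\bl(r)$.}
\end{equation}
This includes $r=r'$, since there are no loops.

\paragraph{A fractional bundle with the same price and profile.}
For an item $\tilde\omega$ and a level $j$, let
$$\Gamma(\tilde\omega,j)=\Prob\big[z^x\in S\ \big|\ \tilde z=\tilde\omega,\ \lambda(z^x)=j\big],$$
and let it be $0$ if the condition has probability zero. Note that $\Gamma(\cdot,\infty)=0$. Define $y:C_{x'}\to[0,1]$ by
$$y(\omega)=\E\big[\Gamma(\tilde z,\lambda(\omega))\ \big|\ z^{x'}=\omega\big].$$
Both $x$ and $x'$ lie on quiet coordinates, so $\|\mathcal{P}_x-\mathcal{P}_{x'}\|_1\le2\nu$. Hence every function $\Psi$ with $|\Psi|\le1$ satisfies
\begin{equation}\label{eq:couple}
\Big|\,\E\big[\one_S(z^x)\,\Psi(\tilde z,\lambda(z^x))\big]-\E\big[\Gamma(\tilde z,\lambda(z^{x'}))\,\Psi(\tilde z,\lambda(z^{x'}))\big]\Big|\ \le\ 2\nu.
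\end{equation}

First take $\Psi=\kappa j/\Pi$ on each finite level $j$, and $\Psi=0$ on the infinite level. On finite levels $\kappa\lambda\le\pi\le\kappa\lambda+\kappa$, and $y$ vanishes on the infinite level. So
\begin{equation}\label{eq:price}
\sum_\omega y(\omega)p(\omega)\ \le\ p(S)+2\nu\Pi+\kappa\ \le\ p(S)+2\kappa.
\end{equation}

Next let $h'=N(y^{x'})$, $\phi=\E_{r'}h-h'$ and $\Psi=N\phi$. None of these depends on coordinate $r'$, and $|\phi|\le1$. The operator $N$ is self-adjoint, so
$$\|\phi\|^2=\langle h-h',\phi\rangle=\E\big[\one_S(z^x)\,\Psi(z)\big]-\E\big[\Gamma(\tilde z,\lambda(z^{x'}))\,\Psi(z)\big].$$
For the last term we used that $\Psi(z)$ is determined by $z^{x'}$. By \eqref{eq:noise}, replacing $\Psi(z)$ with $\Psi(\tilde z)$ changes each term by at most $\sqrt\sigma$. Then \eqref{eq:couple} gives $\|\phi\|^2\le2\sqrt\sigma+2\nu\le\kappa^2$. By \eqref{eq:dom} with $r=r'$, we conclude that $\|h-h'\|\le2\kappa$.

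\paragraph{Rounding.}
Let $S'$ contain each $\omega\in C_{x'}$ independently with probability $y(\omega)$. At any point, $h_{x',S'}-h'$ is a weighted average of independent centered variables of variance at most $1$. Each weight is at most $(3/4)^{|\Lambda|-1}\le\kappa^3$. So $\E\|h_{x',S'}-h'\|^2\le\kappa^3$, and with probability at least $1-\kappa$ we have $\|h_{x',S'}-h\|\le3\kappa$.

In that event, every coordinate $r$ as in \eqref{eq:dom} has $\Inf_r(h_{x',S'})\le(\kappa+3\kappa)^2=\xi$. So $(x',S')$ is tame, and by \eqref{eq:trim},
$$u(S'\cup\{\omega^*\})\ \ge\ 2+\Phi(h)-3\kappa L\ \ge\ \bar u(S^*)-5\kappa L.$$
Thus the expected value of $S'\cup\{\omega^*\}$ under $u$ is at least $\bar u(S^*)-5\kappa L-\kappa(K+2)$. By \eqref{eq:price}, its expected price is at most $p(S^*)+2\kappa$. This proves \eqref{eq:goal}.
\end{proof}

This completes the proof of Proposition~\ref{prop:gadget}.

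\section{Application to queries and computation}\label{sec:app}

We return to the auction of Section~\ref{sec:lift}. The gadget has constant size, and the auction has $m=g|M|$ items.

\subsection{Demand queries.}

\begin{proof}[Proof of Theorem~\ref{thm:query}]
Use the admissible prior in which a planted type is $(w,\{w'\})$, with $w$ and $w'$ independent and uniform. Its support has size at most $q^g+q^{2g}=2^{O(m)}$.

Fix prices $p$. We have $D(\bar U_{w'},p)=\max_j\sum_kD(\bar u_{w'_k+j},p_k)$. For each $j$, the $g$ terms are independent, lie in $[0,K+2]$, and have total mean $\avg(p)$. By Hoeffding's inequality,
$$\Prob_{w'}[\,p\text{ exposes }w'\,]\ \le\ q\exp\!\big(-2\zeta^2g/(K+2)^2\big).$$

Consider an $\alpha$-approximate $\epsilon v_{max}$-BIC mechanism that makes $Q$ queries in expectation, and let $i$ be the agent given by Lemma~\ref{lem:ic}. Run the mechanism with agent $i$ of plain type $w$ and the other agents drawn from their priors. This execution is independent of $w'$, and it makes at most $Q/(1-\epsilon)\le2Q$ queries in expectation. List the prices of its demand queries to agent $i$. Add $p^S$ for each value query $S$ to agent $i$, and for the bundle $S$ that agent $i$ finally receives.

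Suppose no vector on this list exposes $w'$. By Lemma~\ref{lem:hide}, the execution on the type $(w,\{w'\})$, with the same coins and the same other agents, is identical, and its final bundle is not a witness. Therefore
$$\epsilon\ <\ (2Q+1)\,q\exp\!\big(-2\zeta^2g/(K+2)^2\big),$$
which gives $Q\ge2^{\Omega(g)}=2^{\Omega(m)}$ for large $g$.
\end{proof}

\subsection{Succinct valuations.}

Take the code $\Enc:\{0,1\}^d\to\Theta^g$ of Fact~\ref{fact:code} with $\epsilon'=\zeta/(q(K+2))$. A plain type is described by $w$. A planted type is described by a triple $(w,y,\varphi)$, where $y\in\Theta^g$ and $\varphi$ is a set of 3-clauses on $d$ variables. Its valuation is $v_{w,W}$ with
$$W=\{y+\Enc(z):\ z\text{ satisfies }\varphi\}.$$
We use the admissible prior in which the triple of a planted type is uniform. It depends only on $d$, and it can be sampled in polynomial time.

\begin{lemma}\label{lem:decode}
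Given an agent, a vector $y$ and rational prices $p$, we can list in polynomial time all $z$ such that $p$ exposes $y+\Enc(z)$.
\end{lemma}

\begin{proof}
For each shift $j$ and copy $k$, let
$$f_{j,k}(\theta)=\frac{D(\bar u_{y_k+\theta+j},p_k)}{K+2},\qquad
\mathcal{Q}_{j,k}(\theta)=\frac{1+f_{j,k}(\theta)-\E_{\theta'}[f_{j,k}(\theta')]}{q}.$$
Since $f_{j,k}$ takes values in $[0,1]$, each $\mathcal{Q}_{j,k}$ is a probability distribution on $\Theta$. If $p$ exposes $y+\Enc(z)$, then for some $j$,
$$\frac1g\sum_k\mathcal{Q}_{j,k}(\Enc(z)_k)\ >\ \frac1q+\epsilon'.$$
Fix an order on $\Theta$. For $s\in[0,1)$, form the word whose $k$-th symbol is the $s$-quantile of $\mathcal{Q}_{j,k}$. At most $gq$ distinct words arise. For uniform $s$, the expected fraction of positions in which the word agrees with $\Enc(z)$ is the left side above. So one of these words agrees with $\Enc(z)$ in more than $(\frac1q+\epsilon')g$ positions. We list-decode all these words for all $j$, and test each candidate directly.
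\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
To answer a demand query $p$ for the type $(w,y,\varphi)$, we compute $W(p)$ by applying Lemma~\ref{lem:decode} and keeping the assignments that satisfy $\varphi$. By Lemma~\ref{lem:hide}, it suffices to answer the query for $v_{w,W(p)}$. This valuation is the maximum of $\epsilon g\cdot\one[S\ne\emptyset]$ and of polynomially many sums over the $g$ copies. For the former, the empty bundle or a cheapest item is optimal. Each sum is optimized copy by copy, and a copy has constant size. Value queries use the prices $p^S$, and plain types are the case $W=\emptyset$. This proves part 1.

For part 2, suppose that such a mechanism exists, and let $\varphi$ be a 3-CNF formula on $d$ variables. For each agent $i$ in turn, do the following.
\begin{enumerate}
\item Draw $w$ and $y$ independently and uniformly. Give agent $i$ the type $(w,y,\varphi)$, and draw the other types from their priors.
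\item Run the mechanism, and let $S$ be the bundle of agent $i$.
\item Apply Lemma~\ref{lem:decode} to $p^S$, and accept if some listed $z$ satisfies $\varphi$.
\end{enumerate}
This takes polynomial time and never accepts an unsatisfiable formula.

Suppose $z^*$ satisfies $\varphi$. Then $w'=y+\Enc(z^*)$ is uniform and belongs to $W$. By Lemma~\ref{lem:ic}, for some agent $i$ the bundle $S$ is a witness with probability more than $\epsilon$. By Lemma~\ref{lem:hide}, a witness has $W(p^S)\ne\emptyset$, and then we accept. Repeating $O(1/\epsilon)$ times shows that 3-SAT is in $\mathsf{RP}$.
\end{proof}

\end{document}
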